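# Square can first fail at $\aleph_{\omega_1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a supercompact cardinal we obtain a model of GCH in which $\square_\delta$ holds for every infinite cardinal $\delta<\aleph_{\omega_1}$ and weak square fails at $\aleph_{\omega_1}$. So there is no Silver theorem for square, for weak square, or for special Aronszajn trees. This answers questions of Golshani and Levine. In ZFC we show that if $\kappa$ is a singular strong limit of uncountable cofinality and $\square_\delta$ holds for stationarily many $\delta<\kappa$, then there is a $\kappa^+$-Aronszajn tree. This is sharp: from $\omega_1$ supercompact cardinals, it is consistent with GCH that $\square_{\delta,2}$ holds for every infinite cardinal $\delta<\aleph_{\omega_1}$ while $\aleph_{\omega_1+1}$ has the tree property.

## 1. Introduction

For a set $C$ of ordinals, let $\operatorname{acc}(C)=\{\beta\in C:\beta=\sup(C\cap\beta)>0\}$. A sequence $\langle\mathcal C_\alpha:\alpha<\gamma\text{ limit}\rangle$ is *coherent of width $w$* if each $\mathcal C_\alpha$ is a nonempty family of at most $w$ clubs in $\alpha$, and $C\cap\beta\in\mathcal C_\beta$ whenever $C\in\mathcal C_\alpha$ and $\beta\in\operatorname{acc}(C)$. The principle $\square_{\delta,w}$ asserts that there is such a sequence on $\delta^+$ whose clubs have order type at most $\delta$. Jensen's $\square_\delta$ is $\square_{\delta,1}$. Weak square $\square^*_\delta$ is $\square_{\delta,\delta}$, and it is equivalent to the existence of a special $\delta^+$-Aronszajn tree [11].

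By Silver's theorem, GCH cannot first fail at a singular cardinal of uncountable cofinality. Golshani [8] asked whether there is an analogue for special Aronszajn trees.

### Previous results

At countable cofinality, Cummings, Foreman and Magidor [5] showed that $\square_{\aleph_n}$ can hold for all $n$ while $\square_{\aleph_\omega}$ fails. Krueger [12] obtained such a model with no good scale on $\aleph_\omega$. Levine and Mildenberger [17] obtained one in which all scales are good but $\square^*_{\aleph_\omega}$ fails. In the other direction, squares below a singular cardinal yield partial square-like objects [6] and subadditive colourings [14] at its successor.

At uncountable cofinality, the best previous result is a compactness theorem of Levine [16]. If $\kappa$ is a singular strong limit of uncountable cofinality, $\square^*_\delta$ holds for all $\delta$ in a stationary set $S\subseteq\kappa$, and $\prod_{\delta\in S}\delta^+$ carries a good scale, then $\square^*_\kappa$ holds. A good pseudo-scale, meaning one that need not be cofinal, suffices. Levine asked whether its existence follows from the other hypotheses. His non-compactness result at $\aleph_{\omega_1}$ has squares only on a nonstationary set.

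### New results

For an infinite regular $\lambda$, the least singular cardinal of cofinality $\lambda$ is $\lambda^{+\lambda}$. The main case is $\lambda=\omega_1$, where $\lambda^{+\lambda}=\aleph_{\omega_1}$. The extensions below preserve all regular cardinals $\le\lambda$.

**Theorem A.** *Assume GCH. Let $\lambda$ be regular, with a supercompact cardinal above it. In some forcing extension, GCH holds and, for $\kappa=\lambda^{+\lambda}$:*

1. *$\square_\delta$ holds for every infinite cardinal $\delta<\kappa$;*
2. *Chang's conjecture $(\kappa^+,\kappa)\twoheadrightarrow(\lambda^+,\lambda)$ holds;*
3. *there is no good pseudo-scale of length $\kappa^+$ at $\kappa$, and $\square^*_\kappa$ fails.*

This answers the questions of Golshani and Levine negatively. It also shows that the scale hypothesis in Levine's theorem cannot be dropped, even given GCH and full square everywhere below $\kappa$.

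**Theorem B.** *Assume GCH. Let $\lambda$ be regular, with $\lambda$ many supercompact cardinals above it. In some forcing extension, GCH holds and, for $\kappa=\lambda^{+\lambda}$:*

1. *$\square_{\delta,2}$ holds for every infinite cardinal $\delta<\kappa$;*
2. *there are no $\kappa^+$-Aronszajn trees.*

Thus $\aleph_{\omega_1+1}$ can have the tree property while every smaller uncountable regular cardinal carries a special Aronszajn tree. The width $2$ in Theorem B cannot be lowered, by the following ZFC theorem, which has no hypothesis on scales.

**Theorem C.** *Let $\kappa$ be singular of cofinality $\lambda>\omega$, with $\tau^\lambda<\kappa$ for all $\tau<\kappa$. Suppose that $\square_\delta$ holds for stationarily many $\delta<\kappa$. Then there is a $\kappa^+$-Aronszajn tree. If $2^\kappa=\kappa^+$, there is a $\kappa^+$-Souslin tree.*

By Theorem A, the tree in Theorem C cannot in general be made special.

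### Method and credits

We force with a small collapse, followed by the full product of the posets adding squares below $\kappa$. The collapse is chosen by reflection, as in work of Shelah [22], Neeman [19], Hayut [9] and Eskew–Hayut [7]. The new point is to let it range over all suitable small posets. On the target side of a supercompactness embedding, it can then add a generic for the term forcing of the entire construction. It can also thread each coordinate of that generic without collapsing $\kappa^+$. This gives a master condition. The idea of getting master conditions for squares while sparing $\kappa^+$ comes from [5].

Theorem B also uses a branch lemma of Magidor and Shelah [18], and Shani's observation [21] that two threads suffice to analyse ascent paths (see also [20, §4]). Theorem C combines the scale construction of [6, 16] with a recursion in the style of [13, 14]. Levine [16] mentions an unpublished note of Rinot building on his work, which I have not seen.

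## 2. The forcing

We follow [3] for standard facts on forcing, term forcing and lifting embeddings. We write $q\le p$ when $q$ is stronger. A poset is *$\theta$-closed* if decreasing sequences of length $<\theta$ have lower bounds. Products have full support. A product of $(\delta+1)$-strategically closed posets is $(\delta+1)$-strategically closed, and so adds no $\delta$-sequences of ordinals.

An *exact projection* is an order-preserving map $\pi:\mathbb C\to\mathbb S$ with $\pi(1)=1$ such that, whenever $s\le\pi(c)$, there is $c'\le c$ with $\pi(c')=s$. We put
$$\mathbb C\times_\pi\mathbb C=\{(c,c'):\pi(c)=\pi(c')\},$$
ordered coordinatewise. Its two coordinate maps onto $\mathbb C$ are exact projections.

### 2.1 The ground model

Fix a regular $\lambda$. In Sections 2–5 the ground model $V$ satisfies the following.

**(G1)** $\mu>\lambda$ is supercompact, GCH holds at all cardinals $<\lambda$ and all cardinals $\ge\mu$, and $\square_\delta$ holds for all infinite $\delta<\lambda$.

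The last clause is automatic for $\lambda\le\omega_1$. In general it is arranged by the usual Easton iteration below $\lambda$, which preserves GCH, cofinalities and the supercompact cardinals above $\lambda$.

Put $\kappa_i=\mu^{+i}$ for $i\le\lambda$, and $\kappa=\kappa_\lambda$. In Sections 2–5, $\kappa^+$ always means $(\kappa^+)^V$. For Theorem B we also assume:

**(G2)** For unboundedly many successor ordinals $k<\lambda$, we have $V=V'[G_0*G_1]$, where $\kappa_{k+1}$ is supercompact in $V'$, $G_0$ is generic for $\operatorname{Col}(\kappa_k,{<}\kappa_{k+1})$, and $G_1$ is generic for a $\kappa_{k+1}$-directed closed poset $\mathbb G_1\in V'[G_0]$.

To arrange this, take an increasing continuous sequence $\langle\delta_i:i<\lambda\rangle$ above $\lambda$, with $\mu=\delta_0$ and every $\delta_{i+1}$ supercompact. Make $\mu$ indestructible by a $\lambda^+$-closed Laver preparation of size $\mu$ [15]. Then force with the full-support iteration of the posets $\operatorname{Col}(\delta_i^+,{<}\delta_{i+1})$. This iteration is $\mu$-directed closed, preserves GCH from $\mu$ on, and makes $\sup_i\delta_i=\mu^{+\lambda}$. Factoring at stage $i$ gives (G2) with $\kappa_k=\delta_i^+$.

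**Lemma 2.1.** *Assume GCH from $\mu$ on. For $i\le\lambda$, let $\mathbb X_i$ be $(\kappa_i+1)$-strategically closed and of size at most $\kappa_i^+$. Then $\prod_{i\le\lambda}\mathbb X_i$ adds no $\mu$-sequences, preserves cofinalities, and preserves GCH from $\mu$ on.*

*Proof.* The first claim follows from strategic closure. For $i<\lambda$, the product of the factors up to and including $i$ has size at most $\kappa_{i+1}$. The product of the other factors adds no $\kappa_{i+1}$-sequences. Hence every $\kappa_{i+1}$-sequence of ordinals in the extension is added by a poset of size at most $\kappa_{i+1}$.

Every regular cardinal in $(\mu,\kappa]$ is some $\kappa_{i+1}$, and the whole product has size at most $\kappa^+$. So cofinalities are preserved. Counting names gives GCH at each $\kappa_{i+1}$ and above $\kappa$. For limit $i\le\lambda$ we get $2^{\kappa_i}=\kappa_i^{\operatorname{cf}(i)}=\kappa_i^+$, since no $\lambda$-sequences are added. ∎

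### 2.2 Adding squares

Fix $w\in\{1,2\}$. We take $w=1$ for Theorem A and $w=2$ for Theorem B.

Let $\mathbb S(\delta)$ be the standard poset adding a $\square_{\delta,w}$-sequence. A condition is a coherent sequence $s=\langle\mathcal C^s_\alpha:\alpha\le\gamma^s\text{ limit}\rangle$ of width $w$ with order types at most $\delta$, where $\gamma^s<\delta^+$ is zero or a limit. The order is end-extension. This poset has size $2^\delta$ and is $(\delta+1)$-strategically closed. Every condition has extensions with arbitrarily large $\gamma^s$ (see [4]).

For a regular uncountable $\theta\le\delta$, let $\mathbb C(\delta,\theta)$ consist of the pairs $(s,t)$ such that:

- $s\in\mathbb S(\delta)$;
- $t$ is a closed set of ordinals of order type $<\theta$, with $0\in t$ and $\max t=\gamma^s$;
- $t\cap\alpha\in\mathcal C^s_\alpha$ for all $\alpha\in\operatorname{acc}(t)$.

Order these pairs by end-extension in both coordinates, and let $\pi(s,t)=s$.

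**Lemma 2.2.** *Let $\mathbb C=\mathbb C(\delta,\theta)$.*

- *(a) $\pi:\mathbb C\to\mathbb S(\delta)$ is an exact projection.*
- *(b) $\mathbb C$ is $\theta$-closed.*
- *(c) If $w=2$, then $\mathbb C\times_\pi\mathbb C$ is $\theta$-closed.*
- *(d) If $X\subseteq\mathbb C$ is directed and $|X|\le\delta$, then $\pi[X]$ has a lower bound.*

*Proof.* For (a), given $(s,t)$ and $s'\le s$, take $(s',t\cup\{\gamma^{s'}\})$.

Compatible conditions of $\mathbb C$ are comparable, so a set $X$ as in (d) is a chain. We may assume it has no least element. The union $t$ of its second coordinates is then a club of order type at most $\theta$ in some $\gamma<\delta^+$. Extend the union of the first coordinates by $\mathcal C_\gamma=\{t\}$. The resulting condition $s$ proves (d). If $|X|<\theta$, then $(s,t\cup\{\gamma\})\in\mathbb C$, which proves (b). In (c) we get two clubs $t,t'$ in the same ordinal $\gamma$, and we put $\mathcal C_\gamma=\{t,t'\}$. ∎

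### 2.3 The main poset

Let $\mathcal Q$ be the set of all posets in $V_\mu$ that add no sequences of ordinals of length $<\lambda$ and force $\square_{\lambda,w}$. For example, $\mathbb S(\lambda)\in\mathcal Q$. Let $\mathbb L$ be the lottery sum, over $\mathbb Q\in\mathcal Q$, of the iterations
$$\mathbb Q*\dot{\operatorname{Col}}(\lambda^+,{<}\mu)*\dot{\mathbb S}(\lambda^+).$$
Here $\lambda^+$ is computed after forcing with $\mathbb Q$. A generic for $\mathbb L$ selects one $\mathbb Q$ and is generic for the corresponding iteration. Passing to a dense subset, we assume $|\mathbb L|=\mu$.

The poset $\mathbb L$ preserves all regular cardinals $\le\lambda$ and $\ge\mu$. It forces GCH, $\mu=\lambda^{++}$, and $\square_{\delta,w}$ for all infinite $\delta<\mu$. In the extension by $\mathbb L$, let
$$\mathbb P=\prod_{i<\lambda}\mathbb S(\kappa_i).$$
By Lemma 2.1, $\mathbb L*\dot{\mathbb P}$ forces GCH, $\kappa=\lambda^{+\lambda}$, and $\square_{\delta,w}$ for all infinite $\delta<\kappa$. It remains to show that *some condition* forces the other conclusions of Theorem A or B.

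### 2.4 Term posets

Given an $\mathbb L$-name for a poset, its *term poset* consists of the names forced to be its elements, modulo forced equality. It is ordered by $x\le y$ iff $\Vdash_{\mathbb L}x\le y$.

For $i<\lambda$ and regular $\theta\in[\mu,\kappa_i]$, let $\mathbb A_i$ and $\mathbb C_i(\theta)$ be the term posets of $\dot{\mathbb S}(\kappa_i)$ and $\dot{\mathbb C}(\kappa_i,\theta)$. We add one more coordinate, computed in $V$:
$$\mathbb A_\lambda=\mathbb S(\kappa),\qquad\mathbb C_\lambda(\theta)=\mathbb C(\kappa,\theta).$$
For every $i\le\lambda$, these posets have size at most $(\kappa_i^+)^\mu=\kappa_i^+$. By the maximal principle, $\mathbb A_i$ is $(\kappa_i+1)$-strategically closed, and the induced map $\pi:\mathbb C_i(\theta)\to\mathbb A_i$ satisfies Lemma 2.2(a)–(c). For fixed $\theta$, products of these maps also satisfy (a)–(c). Put
$$\mathbb A=\prod_{i<\lambda}\mathbb A_i,\qquad\mathbb B=\mathbb A\times\mathbb A_\lambda,$$
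and let $\mathbb B_{<k}$ and $\mathbb B_{\ge k}$ be the evident subproducts. Lemma 2.1 applies to $\mathbb B$. If $B$ is $\mathbb B$-generic, then $A$, $A_i$, $B_{<k}$ and $B_{\ge k}$ denote the induced generics.

We identify $\mathbb A$ with the term poset of $\dot{\mathbb P}$. If $L\times A$ is generic for $\mathbb L\times\mathbb A$, then $\{a^L:a\in A\}$ generates a $\mathbb P$-generic filter over $V[L]$.

## 3. A master condition

In this section write $\mathbb C_i=\mathbb C_i(\mu)$. In an extension $V[B]$ by $\mathbb B$, let $\mathbb H$ consist of the pairs $(t,p)$ such that:

- $p\in\operatorname{Col}(\lambda,\kappa)$;
- for some $k<\lambda$, $t\in\prod_{i<k}\mathbb C_i$ and $\pi(t(i))\in A_i$ for all $i<k$.

A stronger condition extends $p$, has a domain at least as large, and strengthens each $t(i)$. Because the domains are bounded in $\lambda$, we have $|\mathbb H|=\kappa$. Let $\mathbb Q^*=\mathbb B*\dot{\mathbb H}$.

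**Lemma 3.1.** *$\mathbb Q^*$ adds no sequences of ordinals of length $<\lambda$. It forces $|\kappa|=\lambda$, $\kappa^+=\lambda^+$, and $\square_{\lambda,w}$.*

*Proof.* Consider the conditions $(a,t,p)$ with $t,p\in V$ and $\pi(t(i))=a(i)$ for all $i\in\operatorname{dom}t$. They are dense, because $\mathbb B$ adds no $\lambda$-sequences and $\pi$ is exact.

Given a condition and fewer than $\lambda$ dense open sets, we build a decreasing sequence $(a_\xi,t_\xi,p_\xi)$ of such triples that meets the dense sets in turn. Alongside it we choose $c_\xi\in\prod_{i\le\lambda}\mathbb C_i$ so that
$$\pi(c_\xi)=a_\xi,\qquad t_\xi\subseteq c_\xi,\qquad c_\xi(i)\le c_\eta(i)\ \text{ whenever }\eta<\xi\text{ and }i\notin\operatorname{dom}t_\xi .$$
At the first step and at successor steps, choose the triple and then obtain $c_\xi$ by exactness.

At a limit $\xi<\lambda$, each sequence $\langle c_\eta(i):\eta<\xi\rangle$ has a decreasing tail. The tail starts when $i$ enters the domain of $t_\eta$, or at $0$ if this never happens. Let $c_\xi(i)$ be a lower bound for that tail. Put $a_\xi=\pi(c_\xi)$, $t_\xi=c_\xi\restriction\bigcup_{\eta<\xi}\operatorname{dom}t_\eta$, and $p_\xi=\bigcup_{\eta<\xi}p_\eta$. This continues the construction and proves the first claim.

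Clearly $\kappa$ is collapsed to $\lambda$. The cardinal $\kappa^+$ is preserved, by Lemma 2.1 and because $|\mathbb H|=\kappa$.

In the extension, $A_\lambda$ gives a coherent sequence of width $w$ on $\lambda^+$, with order types at most $\kappa<\lambda^+$. Take a coherent sequence $\langle d_\epsilon:\epsilon\le\kappa\text{ limit}\rangle$ of width one with order types at most $\lambda$. A long enough condition in the poset for adding $\square_\lambda$ provides one. Replace each club $C$ by the image of $d_{\operatorname{ot}(C)}$ under the increasing enumeration of $C$. The result is a $\square_{\lambda,w}$-sequence. ∎

Fix $j:V\to M$ with critical point $\mu$, $j(\mu)>\chi$, and ${}^\chi M\subseteq M$. Take $\chi$ so large that the posets above have rank and size below $\chi$, and $M$ agrees with $V$ about them and about Lemma 3.1. Then
$$\mathbb Q^*\in j(\mathcal Q).$$
Also $j(\lambda)=\lambda$, $j(\kappa)=\sup_{i<\lambda}j(\kappa_i)$, and $\sup j[\kappa^+]<j(\kappa^+)$.

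**Lemma 3.2.** *In a generic extension of $V$ there are $B*H$, generic for $\mathbb Q^*$ over $V$, and $L^**P^*$, generic for $j(\mathbb L*\dot{\mathbb P})$ over $M$, such that:*

1. *$M[L^*]$ is an extension of $M[B*H]$ by $\operatorname{Col}(\lambda^+,{<}j(\mu))*\dot{\mathbb S}(\lambda^+)$;*
2. *$|\kappa|=\lambda$ and $\kappa^+=\lambda^+$ hold in both $M[B*H]$ and $M[L^**P^*]$;*
3. *$j(a)^{L^*}\in P^*$ for every $a\in A$.*

*Proof.* Choose $L^*$ so that it selects $\mathbb Q^*$ in the lottery and begins with $B*H$. This gives (1). The forcing after $\mathbb Q^*$ adds no $\lambda$-sequences, so (2) will hold for any choice of $P^*$.

For $i<\lambda$, let $H_i=\{t(i):(t,p)\in H,\ i\in\operatorname{dom}t\}$. This is a directed subset of $\mathbb C_i$. By exactness and genericity, every member of $A_i$ lies above $\pi(c)$ for some $c\in H_i$.

The restriction of $j$ to $\bigcup_{i<\lambda}\mathbb C_i$ belongs to $M$. So $M[L^*]$ contains the sequence of sets
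$$X_i=\{j(c)^{L^*}:c\in H_i\}\qquad(i<\lambda).$$
If $c\le c'$ in the term order, then $j(\mathbb L)$ forces $j(c)\le j(c')$. Hence, in $M[L^*]$, $X_i$ is a directed subset of $\mathbb C(j(\kappa_i),j(\mu))$ of size at most $\lambda$. Working in $M[L^*]$, use Lemma 2.2(d) to choose a lower bound $m(i)$ for each $\pi[X_i]$.

Then $m$ is a condition in $j(\dot{\mathbb P})^{L^*}$. For $a\in A$ and $i<\lambda$ we have $j(a)(i)=j(a(i))$, so $m\le j(a)^{L^*}$. Choose $P^*$ containing $m$. ∎

## 4. Proof of Theorem A

Let $w=1$. We claim that some condition of $\mathbb L*\dot{\mathbb P}$ forces:

$(*)$ For every $f:{}^{<\omega}\kappa^+\to\kappa$ there is $X\subseteq\kappa^+$ with $\lambda\subseteq X$, $|X|=\lambda^+$, and $|f[{}^{<\omega}X]|\le\lambda$.

Otherwise there is a name $\dot f$ which every condition forces to be a counterexample. Take generics as in Lemma 3.2, and let $f^*=j(\dot f)^{L^**P^*}$. The set $X=j[\kappa^+]$ belongs to $M$ and contains $\lambda$ as a subset. It has size $\lambda^+$ in $M[L^**P^*]$.

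Every finite sequence from $X$ is $j(x)$ for some $x\in{}^{<\omega}\kappa^+$. By the maximal principle, there are densely many $a\in\mathbb A$ for which some $\mathbb L$-name $\dot\tau$ satisfies $(1,a)\Vdash\dot f(x)=\dot\tau$. Choose such an $a$ in $A$. By Lemma 3.2(3),
$$f^*(j(x))=j(\dot\tau)^{L^*}.$$
This ordinal is below $j(\kappa_i)$ for some $i<\lambda$. In $V$, define a partial function $h:\mathbb L\to\kappa_i$ by letting $h(l)=\xi$ iff $\xi<\kappa_i$ and $l\Vdash\dot\tau=\xi$. Then $f^*(j(x))$ is the unique element of $j(h)[L^*]$.

Let $\mathcal F$ be the set of all partial functions from $\mathbb L$ into some $\kappa_i$ with $i<\lambda$. It has size $\kappa$, and $j\restriction\mathcal F\in M$. We have shown that every value of $f^*$ on ${}^{<\omega}X$ is determined by $L^*$ and a member of $j[\mathcal F]$. So in $M[L^**P^*]$ there are at most $|\kappa|=\lambda$ such values. But $f^*$ is a counterexample, by elementarity. This contradiction proves the claim.

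Work in an extension where $(*)$ holds. Since $\omega\subseteq X$, a single $f$ can code the values below $\kappa$ of countably many Skolem functions. So every structure in a countable language whose universe includes $\kappa^+$ has an elementary substructure $N$ with
$$\lambda\subseteq N,\qquad|N\cap\kappa|=\lambda,\qquad|N|=|N\cap\kappa^+|=\lambda^+ .$$
This gives (2).

Clause (3) is a standard consequence, and we recall the argument. Let $\langle f_\beta:\beta<\kappa^+\rangle$ be a sequence of functions from $\lambda$ to $\kappa$, increasing modulo bounded sets. A point $\alpha$ of cofinality $>\lambda$ is *good* if there is an unbounded $Y\subseteq\alpha$ such that $\langle f_\beta(i):\beta\in Y\rangle$ is strictly increasing for all large $i$. In that case every unbounded subset of $\alpha$ contains such a $Y$ [16, §2.1]. The sequence is a good pseudo-scale if, on some club, all points of cofinality $>\lambda$ are good.

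Given a club $E\subseteq\kappa^+$, take $N\prec H(\kappa^{++})$ as above, containing $E$ and the sequence. Each $\beta\in N\cap\kappa^+$ has $|N\cap\beta|\le\lambda$, so $N\cap\kappa^+$ has order type $\lambda^+$. Its supremum $\alpha$ lies in $E$. For $\beta\in N\cap\kappa^+$, all values $f_\beta(i)$ lie in $N\cap\kappa$, which has size $\lambda$. Hence $\alpha$ is not good, and there is no good pseudo-scale. Since $\square^*_\kappa$ implies the existence of a good scale [2, 4], it fails. ∎

## 5. Proof of Theorem B

Now let $w=2$ and assume (G2). We take the $\alpha$th level of any $\kappa^+$-tree to be a subset of $\{\alpha\}\times\kappa$. A *cofinal branch* is a chain meeting every level.

We first show that it is enough to find a branch after forcing with $\mathbb L\times\mathbb B$. We then prove a compactness property of $V[B]$. Finally we use Lemma 3.2 to verify the hypothesis of that property.

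### 5.1 The term forcing adds no branches

The next lemma is due to Magidor and Shelah [18] for $\lambda=\omega$. We include a proof that works for every $\lambda$.

**Lemma 5.1.** *Work in any model $W$ in which $\kappa$ is a strong limit of cofinality $\lambda$, $\lambda<\mu<\kappa$, $|\mathbb L|\le\mu$, and $\mathbb X$ is $\mu^+$-closed. Let $L\times X$ be generic for $\mathbb L\times\mathbb X$, and let $T\in W[L]$ be a $\kappa^+$-tree. Then every cofinal branch of $T$ in $W[L][X]$ belongs to $W[L]$.*

*Proof.* Suppose not. Working below a condition, assume that $\dot b$ is forced to be a cofinal branch outside $W[L]$. For $x\in\mathbb X$, let $\dot b_x$ be the $\mathbb L$-name for
$$\{u:\exists l\in L\ \ (l,x)\Vdash u\in\dot b\}.$$
This is forced to be a bounded, downward closed chain. As $|\mathbb L|\le\mu$, some $h(x)<\kappa^+$ is forced to be above all its levels.

Say that $x$ *reaches* $\alpha$ if $\mathbb L$ forces that $\dot b_x$ meets level $\alpha$. Say that $x,y$ are *separated* if $\mathbb L$ forces that $\dot b_x\cup\dot b_y$ is not a chain. Both properties persist under strengthening.

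Given $l,x,y$, there are extensions $l',x',y'$ such that $(l',x')$ and $(l',y')$ put distinct nodes of one level into $\dot b$. To see this, work in $W[L]$ with $l\in L$. Two extensions of $x$ disagree about some level, and an extension of $y$ deciding that level disagrees with one of them.

Running through all $l\in\mathbb L$ and using closure, we see that every $x$ has two separated extensions. In the same way, $x$ has an extension reaching any given level. By building a binary tree of conditions of height $\mu$, we see that $x$ has $\mu^+$ pairwise separated extensions.

*Claim. For every $\tau<\kappa$, each $x$ has $\tau$ pairwise separated extensions.*

We may assume $\tau\ge\mu^+$. By recursion on $\epsilon<(2^\tau)^+$, choose $x_\epsilon\le x$ and pairwise separated $x_\epsilon^\eta\le x_\epsilon$ for $\eta<\mu^+$. Require that $x_\epsilon$ reach a level above $h(x_\zeta^\eta)$ for all $\zeta<\epsilon$ and $\eta<\mu^+$.

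Let $\zeta<\epsilon$. If $x_\zeta^\eta$ is not separated from $x_\epsilon$, then some $l\in\mathbb L$ forces $\dot b_{x^\eta_\zeta}\subseteq\dot b_{x_\epsilon}$. No $l$ can do this for two values of $\eta$. So there is $\eta(\zeta,\epsilon)<\mu^+$ such that $x_\zeta^{\eta(\zeta,\epsilon)}$ is separated from $x_\epsilon$. By the Erdős–Rado theorem, this colouring has a constant value $\eta$ on the pairs from some set of size $\tau$. The conditions $x^\eta_\zeta$, for $\zeta$ in that set, prove the claim.

Let $\langle\tau_i:i<\lambda\rangle$ be an increasing sequence of infinite cardinals cofinal in $\kappa$. Build conditions $x_s$ for $s\in\bigcup_{i\le\lambda}\prod_{k<i}\tau_k$, decreasing along branches, so that the immediate successors of each node are pairwise separated. There are only $\kappa$ sequences $s$ of length $<\lambda$. Choose $\alpha<\kappa^+$ above all their values $h(x_s)$.

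For each $s$ of length $\lambda$, choose $l_s\in\mathbb L$ and an extension of $x_s$ which together decide the node $u_s$ of $\dot b$ on level $\alpha$. There are more than $\kappa$ such $s$, so two of them give the same pair $(l_s,u_s)$. Then $l_s$ forces that the two separated conditions at their splitting point determine chains lying below $u_s$. This is a contradiction. ∎

**Lemma 5.2.** *Let $L\times B$ be generic for $\mathbb L\times\mathbb B$, and let $P$ be the induced $\mathbb P$-generic filter. If $T\in V[L*P]$ is a $\kappa^+$-tree, then every cofinal branch $b$ of $T$ in $V[L][B]$ belongs to $V[L*P]$.*

*Proof.* Fix $l\in L$. Let $\mathbb A_i^l$ and $\mathbb A_i^{-l}$ be the term posets computed below $l$ and below its Boolean complement, respectively. Mixing of names gives $\mathbb A_i\cong\mathbb A_i^l\times\mathbb A_i^{-l}$ for $i<\lambda$. Therefore
$$\mathbb B\cong\mathbb A^l\times\mathbb R\times\mathbb A_0^{-l},\qquad\text{where }\ \mathbb A^l=\prod_{i<\lambda}\mathbb A_i^l\ \text{ and }\ \mathbb R=\mathbb A_\lambda\times\prod_{0<i<\lambda}\mathbb A_i^{-l}.$$
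Let $A^l$ and $R$ be the induced generics. The filter $P$, and hence $T$, belongs to $V[A^l][L]$.

The last factor has size at most $\mu^+$, so one of its conditions decides cofinally many nodes of $b$. Thus $b\in V[A^l][L][R]$. By §2.4 with $\theta=\mu^+$, the poset $\mathbb R$ is a projection of a $\mu^+$-closed poset. That poset is still $\mu^+$-closed in $V[A^l]$, which has no new $\mu$-sequences. Lemma 5.1, applied in $V[A^l]$, gives $b\in V[L][A^l]$.

For each $l\in L$, choose an $\mathbb A^l$-name $\dot b_l\in V[L]$ for $b$. Since $|\mathbb L|=\mu$ and $\mathbb B$ adds no $\mu$-sequences over $V$, it adds none over $V[L]$. So $\langle\dot b_l:l\in L\rangle\in V[L]$. Take $a\in A$ forcing over $V[L]$ that all these names have the same value. Let $\dot b$ be the $\mathbb A$-name corresponding to $l=1$. We claim that
$$b=\{u:\exists a'\le a\ \ ((a')^L\in P\text{ and }a'\Vdash^{V[L]}_{\mathbb A}u\in\dot b)\}.$$
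The right side belongs to $V[L*P]$, so this will finish the proof.

The inclusion $\subseteq$ is clear. Conversely, let $a'$ witness that $u$ belongs to the right side. There are $a''\in A$ and $l\in L$ with $l\Vdash a''\le a'$. So the image of $a'$ in $\mathbb A^l$ lies in $A^l$. Since $a'\le a$, the condition $a'$ forces $u\in\dot b_l$. As $\dot b_l$ depends only on the factor $\mathbb A^l$, the image of $a'$ already forces this. Hence $u\in b$. ∎

### 5.2 A compactness property of $V[B]$

**Lemma 5.3.** *Let $k$ be as in (G2), and let $\theta=\kappa_k$. There is an exact projection $\sigma:\mathbb D\to\mathbb B_{\ge k}$ with the following properties.*

1. *$\mathbb D\times_\sigma\mathbb D$ is $\theta$-closed.*
2. *Let $B_{<k}\times D$ be generic for $\mathbb B_{<k}\times\mathbb D$, and let $B$ be the induced $\mathbb B$-generic. In $V[B_{<k}][D]$ there is an elementary embedding $e$ of $V[B]$ into a transitive class, with critical point $\kappa_{k+1}$ and $\sup e[\kappa^+]<e(\kappa^+)$.*

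*Proof.* Put $\delta=\kappa_{k+1}$ and write $V=V'[G_0*G_1]$ as in (G2). Let $\mathbb C=\prod_{k\le i\le\lambda}\mathbb C_i(\theta)$. Let $C$ be $\mathbb C$-generic over $V$, with coordinates $C_i$ and projection $B_{\ge k}$. In $V'$, take an embedding $e:V'\to N'$ witnessing that $\delta$ is supercompact to a degree well above $\kappa^+$ and the size of $\mathbb G_1*\dot{\mathbb C}$. Then $\sup e[\kappa^+]<e(\kappa^+)$. We lift $e$ by forcing three times over $V[C]$.

First, $\mathbb G_1*\dot{\mathbb C}$ is $\theta$-closed and has size less than $e(\delta)$, so the Lévy collapse absorbs it [3, §14]. Forcing with $\operatorname{Col}(\theta,{<}e(\delta))$, we obtain a generic $G_0^*\supseteq G_0$ for $e(\operatorname{Col}(\theta,{<}\delta))$ with $G_1*C\in N'[G_0^*]$. Lift $e$ to $V'[G_0]$.

Second, $e[G_1]\in N'[G_0^*]$ is directed and has size less than $e(\delta)$. Force with $e(\mathbb G_1)$ below a lower bound for it, and lift to $e:V\to N$.

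Third, the sequence $\langle e[C_i]:k\le i\le\lambda\rangle$ belongs to $N$. There each $e[C_i]$ is directed and has size at most $\theta\le e(\kappa_i)$. Apply Lemma 2.2(d), inside the extension by $e(\mathbb L)$ when $i<\lambda$, and use the maximal principle. This gives a lower bound for $e[A_i]$ in $e(\mathbb A_i)$. Choosing these bounds in $N$, we get $m\in e(\mathbb B_{\ge k})$ below every member of $e[B_{\ge k}]$. Force with $e(\mathbb C)$ below a condition projecting to $m$, and lift $e$ to $V[B_{\ge k}]$.

At each stage, the target model is closed under sequences of length $<\theta$ in the current universe. So all three posets are $\theta$-closed there. Let $\dot{\mathbb E}$ be a $\mathbb C$-name for their iteration. Put $\mathbb D=\mathbb C*\dot{\mathbb E}$ and $\sigma(c,\dot x)=\pi(c)$. This is an exact projection, and (1) follows from Lemma 2.2(c).

Finally, $k$ is a successor, so $|\mathbb B_{<k}|\le\theta<\delta$. Hence $e$ also lifts through $\mathbb B_{<k}$, which gives (2). ∎

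**Lemma 5.4.** *The following holds in $V[B]$, for every $\mathbb B$-generic $B$. Let $J\subseteq\kappa^+$ be unbounded, and let $U$ be an ultrafilter on a set $Y$ of size $<\kappa$. For $y\in Y$, let $\prec_y$ be a relation on $J$ contained in the ordinal order. Suppose that:*

- *(i) if $\alpha<\beta\prec_y\gamma$, then $\alpha\prec_y\beta$ iff $\alpha\prec_y\gamma$;*
- *(ii) if $\alpha<\beta$ are in $J$, then $\{y:\alpha\prec_y\beta\}\in U$.*

*Then for some $y$ there is a $\prec_y$-chain that is unbounded in $\kappa^+$.*

*Proof.* Let $|Y|\le\kappa_n$ with $n<\lambda$, and choose $k>n+1$ as in (G2). Let $\mathbb F=\mathbb D\times_\sigma\mathbb D$. Forcing over $V[B]$, obtain $F$ projecting to $B_{\ge k}$ such that $B_{<k}\times F$ is generic for $\mathbb B_{<k}\times\mathbb F$. Let $D^0,D^1$ be the two coordinates of $F$, and let $W=V[B_{<k}][F]$.

The model $W$ is obtained from $V$ by the $(\kappa_{n+1}+1)$-strategically closed poset $\mathbb F\times\prod_{n<i<k}\mathbb A_i$, followed by a poset of size at most $\kappa_{n+1}$. Hence $\operatorname{cf}^W(\kappa^+)>\kappa_{n+1}$.

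For $\epsilon<2$, take an embedding $e^\epsilon$ in $V[B_{<k}][D^\epsilon]$ as in Lemma 5.3. Choose $\gamma^\epsilon\in e^\epsilon(J)$ above $e^\epsilon[\kappa^+]$, and put
$$z_y^\epsilon=\{\alpha\in J:(e^\epsilon(\alpha),\gamma^\epsilon)\in e^\epsilon(\prec_y)\}.$$
By (i) and elementarity,
$$\beta\in z^\epsilon_y\quad\text{implies}\quad z^\epsilon_y\cap\beta=\{\alpha:\alpha\prec_y\beta\}.\tag{$\dagger$}$$
Since $|U|\le\kappa_{n+1}$ is below the critical point, $e^\epsilon(U)=e^\epsilon[U]$. So (ii) gives $\{y:\alpha\in z_y^\epsilon\}\in U$ for every $\alpha\in J$.

It follows that $J=\bigcup_{y\in Y}(z^0_y\cap z^1_y)$. As $\operatorname{cf}^W(\kappa^+)>|Y|$, some $z^0_y\cap z^1_y$ is unbounded. By $(\dagger)$, the sets $z_y^0$ and $z_y^1$ are then equal to a single unbounded $\prec_y$-chain $z$.

It remains to see that $z\in V[B]$. Work over $V[B_{<k}]$. Choose $\mathbb D$-names $\dot z^\epsilon$ whose values under $D^\epsilon$ are $z$, and choose $(d^0,d^1)\in F$ forcing that these two values agree. We claim that
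$$z=\{\alpha:\exists d\le d^0\ \ (\sigma(d)\in B_{\ge k}\text{ and }d\Vdash\alpha\in\dot z^0)\}.$$
The inclusion $\subseteq$ is clear. Suppose that $d$ is a witness for some $\alpha\notin z$. Choose $d'\le d^1$ in $D^1$ forcing $\alpha\notin\dot z^1$. The conditions $\sigma(d)$ and $\sigma(d')$ have a common extension. By exactness, $d$ and $d'$ have extensions with the same projection. These form a condition of $\mathbb F$ below $(d^0,d^1)$ which forces the two values to differ, a contradiction. ∎

### 5.3 The tree property

Suppose that no condition of $\mathbb L*\dot{\mathbb P}$ forces the tree property at $\kappa^+$. Then there is a name $\dot T$ which every condition forces to be a $\kappa^+$-Aronszajn tree. Take generics as in Lemma 3.2.

For $n<\lambda$ and finite $x\subseteq\kappa^+$, let $\varphi_n(x)$ be the statement that some chain of $\dot T$ meets $\{\alpha\}\times\kappa_n$ for every $\alpha\in x$. Call $x$ *$n$-linked* if $(l,a)\Vdash\varphi_n(x)$ for some $l\in\mathbb L$ and $a\in A$. This notion is the same in $M[B]$ and $V[B]$.

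**Step 1.** *In $V[B]$ there are $n<\lambda$ and an unbounded $I\subseteq\kappa^+$ all of whose finite subsets are $n$-linked.*

In $M[L^**P^*]$, take a node on level $\sup j[\kappa^+]$ of the tree named by $j(\dot T)$. For $\alpha<\kappa^+$, its predecessor on level $j(\alpha)$ has second coordinate below $j(\kappa_n)$ for some $n<\lambda$. Since $\kappa^+=\lambda^+$ in this model, a single $n$ works for all $\alpha$ in an unbounded set $I^*$.

Let $x\subseteq I^*$ be finite. By density, there is $a\in A$ such that $\mathbb L$ forces that $a$ decides $\varphi_n(x)$. Then $j(a)^{L^*}$ decides $j(\varphi_n(x))$. This condition belongs to $P^*$, and the statement is true in $M[L^**P^*]$. So there is $l^*\in j(\mathbb L)$ with $(l^*,j(a))\Vdash j(\varphi_n(x))$. By elementarity, $x$ is $n$-linked.

Neither $\mathbb S(\lambda^+)$ nor $j(\dot{\mathbb P})^{L^*}$ adds subsets of $\lambda^+=\kappa^+$. So $I^*$ lies in the extension of $M[B*H]$ by the $\kappa^+$-closed collapse. Take a collapse condition forcing that $\dot I^*$ is unbounded and has only $n$-linked finite subsets. Below it, build a decreasing $\kappa^+$-sequence of conditions putting larger and larger ordinals into $\dot I^*$. These ordinals form an unbounded set $I'\in M[B*H]$ whose finite subsets are $n$-linked. Since $|\mathbb H|=\kappa$, one condition of $H$ forces unboundedly many ordinals into $I'$. This gives the required $I\in M[B]\subseteq V[B]$.

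**Step 2.** *Applying Lemma 5.4.*

Work in $V[B]$. Using $A$, we regard $\dot T$ as an $\mathbb L$-name. For each finite $x\subseteq I$, choose $l_x\in\mathbb L$ and ordinals $\xi_{x,\alpha}<\kappa_n$ such that $l_x$ forces $\{(\alpha,\xi_{x,\alpha}):\alpha\in x\}$ to be a chain of $\dot T$.

Let $Y=\mathbb L\times\kappa_n$. Let $\mathcal U$ be an ultrafilter on $[I]^{<\omega}$ containing $\{x:\alpha\in x\}$ for each $\alpha\in I$. For $\alpha\in I$, the map $g_\alpha(x)=(l_x,\xi_{x,\alpha})$ is defined $\mathcal U$-almost everywhere. It sends $\mathcal U$ to an ultrafilter $U_\alpha$ on $Y$. There are fewer than $\kappa$ ultrafilters on $Y$, so $U_\alpha$ has a constant value $U$ on an unbounded set $J\subseteq I$.

Let $\alpha<\beta$ be in $J$. Define $p:Y\to Y$ by
$$p(l,\zeta)=(l,\xi)\quad\text{if }\xi<\kappa_n\text{ and }l\Vdash(\alpha,\xi)<_{\dot T}(\beta,\zeta).$$
There is at most one such $\xi$. If there is none, define $p(l,\zeta)$ arbitrarily. For every $x$ containing $\alpha$ and $\beta$, the displayed case applies to $g_\beta(x)$, and $p(g_\beta(x))=g_\alpha(x)$. So the displayed case applies on a set in $U$, and $p$ sends $U$ to $U$. A map sending an ultrafilter to itself is the identity on a set in that ultrafilter [1, §9]. Therefore
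$$\{(l,\xi)\in Y:l\Vdash(\alpha,\xi)<_{\dot T}(\beta,\xi)\}\in U.$$

For $y=(l,\xi)$, let $\alpha\prec_y\beta$ mean that $l\Vdash(\alpha,\xi)<_{\dot T}(\beta,\xi)$. We have just verified hypothesis (ii) of Lemma 5.4. Hypothesis (i) holds because $\dot T$ is forced to be a tree. So there is an unbounded $\prec_y$-chain for some $y=(l,\xi)$.

Let $L$ be $\mathbb L$-generic over $V[B]$ with $l\in L$, and let $P$ be the induced $\mathbb P$-generic filter. The tree $\dot T^{L*P}$ has a cofinal branch in $V[L][B]$. By Lemma 5.2 this branch lies in $V[L*P]$, contrary to the choice of $\dot T$.

So some condition forces the tree property at $\kappa^+$. Together with §2.3, this proves Theorem B. ∎

## 6. Proof of Theorem C

We now work in ZFC, with $\kappa$ and $\lambda$ as in Theorem C. Let $\nu=(2^\lambda)^+$, so that $\nu<\kappa$. We first build a partial square on the points of cofinality at least $\nu$. We then fill in the remaining points at the cost of increasing the width.

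**Lemma 6.1.** *There are a set $\Gamma$ of limit ordinals below $\kappa^+$, containing all those of cofinality $\ge\nu$, and clubs $C_\alpha\subseteq\alpha$ of order type $<\kappa$ for $\alpha\in\Gamma$, such that*
$$\beta\in\operatorname{acc}(C_\alpha)\quad\text{implies}\quad\beta\in\Gamma\text{ and }C_\beta=C_\alpha\cap\beta .$$

*Proof.* Let $\langle\kappa_i:i<\lambda\rangle$ be an increasing continuous sequence of cardinals above $\nu$, cofinal in $\kappa$. The set $S$ of limit $i<\lambda$ such that $\square_{\kappa_i}$ holds is stationary. For $i\in S$, fix a square sequence $\langle C^i_\xi:\xi<\kappa_i^+\rangle$, with $C^i_\xi=\emptyset$ for non-limit $\xi$. Since $\kappa_i$ is singular, we may assume all its order types are less than $\kappa_i$ [2]. Below, $<^*$ means $<$ for all large $i\in S$.

Any $\kappa$ functions in $\prod_{i\in S}\kappa_i^+$ have a $<^*$-bound in that product. Moreover, by a theorem of Shelah [10, Chapter 24], a $<^*$-increasing sequence whose length has cofinality $>2^\lambda$ has an *exact* upper bound. This is an upper bound $f$ such that every $g<^*f$ is $<^*$ some member of the sequence. It is a least upper bound, so it can be taken in the product whenever the sequence is bounded there. We can therefore build a $<^*$-increasing sequence $\langle f_\alpha:\alpha<\kappa^+\rangle$ in the product such that:

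- if $\operatorname{cf}\alpha=\omega$, then $f_\alpha$ is the pointwise supremum along some cofinal $\omega$-sequence;
- if $\operatorname{cf}\alpha\ge\nu$, then $f_\alpha$ is an exact upper bound of its predecessors.

As $\lambda>\omega$, in the first case every cofinal $\omega$-sequence gives the same supremum for all large $i$. Define
$$E_\alpha=\{\beta<\alpha:f_\beta(i)\in\operatorname{acc}(C^i_{f_\alpha(i)})\text{ for all large }i\in S\}.$$
These sets have four properties.

(a) *If $\beta\in E_\alpha$, then $E_\beta=E_\alpha\cap\beta$.* Indeed, $C^i_{f_\beta(i)}=C^i_{f_\alpha(i)}\cap f_\beta(i)$ for all large $i$.

(b) *$E_\alpha$ contains the supremum of any $\omega$-sequence from it that is bounded in $\alpha$.* This follows from continuity at cofinality $\omega$, since $\lambda>\omega$.

(c) *$|E_\alpha|<\kappa$.* By Fodor's lemma, there are a stationary $S'\subseteq S$ and an infinite $\tau<\kappa$ with $|C^i_{f_\alpha(i)}|\le\tau$ for $i\in S'$. For $\beta\in E_\alpha$, the function $f_\beta\restriction S'$ eventually agrees with a member of $\prod_{i\in S'}(C^i_{f_\alpha(i)}\cup\{0\})$. Distinct $\beta$ give distinct members, so $|E_\alpha|\le\tau^\lambda<\kappa$.

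(d) *If $\operatorname{cf}\alpha\ge\nu$, then $E_\alpha$ is unbounded in $\alpha$.* By exactness, $f_\alpha(i)$ is a limit ordinal for all large $i$. Start with any $\beta_0<\alpha$. Given $\beta_n$, let $g_n(i)$ be the least member of $C^i_{f_\alpha(i)}$ above $f_{\beta_n}(i)$, which is defined for all large $i$. By exactness, choose $\beta_{n+1}\in(\beta_n,\alpha)$ with $g_n<^*f_{\beta_{n+1}}$. Then $\sup_n\beta_n\in E_\alpha$.

Let $\Gamma$ be the set of limit $\gamma$ such that $E_\alpha\cap\gamma$ is unbounded in $\gamma$ for some $\alpha\ge\gamma$. The set $E_\alpha\cap\gamma$ does not depend on the choice of such an $\alpha$. If $\operatorname{cf}\gamma=\omega$, it equals $E_\gamma$ by (a) and (b). If $\operatorname{cf}\gamma>\omega$, any two candidates have unbounded intersection by (b), so they agree by (a). Let $C_\gamma$ be the closure of this set in $\gamma$. The independence of $\alpha$ gives coherence, and (c) and (d) give the remaining claims. ∎

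**Lemma 6.2.** *There are a stationary set $Z\subseteq\kappa^+$ of points of cofinality $\nu$, and a coherent sequence $\langle\mathcal C_\alpha:\alpha<\kappa^+\text{ limit}\rangle$ of width $\nu$, such that $\operatorname{acc}(C)\cap Z=\emptyset$ for every club $C$ in the sequence.*

*Proof.* Start with Lemma 6.1. For some $\epsilon<\kappa$ of cofinality $\nu$, the set $Z=\{\alpha\in\Gamma:\operatorname{ot}(C_\alpha)=\epsilon\}$ is stationary. From each $C_\alpha$ of order type greater than $\epsilon$, delete the first $\epsilon+1$ elements. This preserves coherence and ensures that $\operatorname{acc}(C_\alpha)\subseteq\Gamma\setminus Z$ for all $\alpha\in\Gamma$.

By recursion on $\alpha<\kappa^+$ we construct sets $D(\alpha,\xi)\subseteq\alpha$ for $\xi<\nu$, each closed in $\alpha$, such that:

1. the sets $D(\alpha,\xi)$ increase with $\xi$, and their union is $\alpha$;
2. if $\beta\in D(\alpha,\xi)$, then $D(\beta,\xi)=D(\alpha,\xi)\cap\beta$;
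3. if $\alpha\in\Gamma\setminus Z$, then $\operatorname{acc}(C_\alpha)\subseteq D(\alpha,0)$;
4. if $\alpha\in Z$, then every $D(\alpha,\xi)$ is bounded in $\alpha$.

Let $D(0,\xi)=\emptyset$. At a stage $\alpha>0$, call $x\subseteq\alpha$ a *$\xi$-chain* if $\beta\in D(\beta',\xi)$ for all $\beta<\beta'$ in $x$. If $\alpha\in\Gamma$, then $\operatorname{acc}(C_\alpha)$ is a $0$-chain, by coherence and (3).

We will choose $\xi$-chains $x_\xi$ that increase with $\xi$ and whose union is cofinal in $\alpha$. Each will be empty, have a maximum, or be unbounded in $\alpha$. We then put
$$D(\alpha,\xi)=\bigcup_{\beta\in x_\xi}\bigl(D(\beta,\xi)\cup\{\beta\}\bigr).$$
By (2), the sets in this union end-extend one another. So $D(\alpha,\xi)$ is closed in $\alpha$, and (1) and (2) hold at $\alpha$. There are four cases.

- If $\alpha=\beta+1$, let $x_\xi=\{\beta\}$.
- If $\alpha\in Z$, choose an increasing cofinal sequence $\langle\alpha_\eta:\eta<\nu\rangle$ in $\operatorname{acc}(C_\alpha)$, and let $x_\xi=\{\alpha_\eta:\eta\le\xi\}$. This gives (4).
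- If $\alpha\in\Gamma\setminus Z$ and $\operatorname{acc}(C_\alpha)$ is unbounded in $\alpha$, let $x_\xi=\operatorname{acc}(C_\alpha)$. This gives (3).
- Otherwise $\alpha$ is a limit of cofinality $<\nu$. Let $y=\{\max\operatorname{acc}(C_\alpha)\}$ if $\alpha\in\Gamma$ and $\operatorname{acc}(C_\alpha)\neq\emptyset$, and let $y=\emptyset$ if not. Choose a cofinal $x\subseteq\alpha$ of size $<\nu$ with $y\subseteq x$. By (1) and the regularity of $\nu$, $x$ is a $\xi_0$-chain for some $\xi_0<\nu$. Let $x_\xi=y$ for $\xi<\xi_0$, and $x_\xi=x$ for $\xi\ge\xi_0$. Clause (3) is vacuous if $y=\emptyset$, and otherwise follows from (3) at the member of $y$.

For limit $\alpha$, let $\mathcal C_\alpha$ consist of those $D(\alpha,\xi)$ that are unbounded in $\alpha$, together with $C_\alpha$ if $\alpha\in\Gamma$. If $\alpha\notin\Gamma$, then $\operatorname{cf}\alpha<\nu$, so $\mathcal C_\alpha$ is nonempty by (1). Coherence follows from (2) and the coherence of the $C_\alpha$. By (2) and (4), no $D(\alpha,\xi)$ has an accumulation point in $Z$. ∎

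The sequence of Lemma 6.2 has no *thread*, that is, no club $E\subseteq\kappa^+$ with $E\cap\alpha\in\mathcal C_\alpha$ for all $\alpha\in\operatorname{acc}(E)$. Indeed, there would be $\beta<\alpha$ in $\operatorname{acc}(E)$ with $\beta\in Z$, contrary to the lemma. By a theorem of Todorcevic [24], if a regular uncountable cardinal $\theta$ carries a coherent sequence of width less than $\theta$ with no thread, then there is a $\theta$-Aronszajn tree. This proves the first assertion of Theorem C.

Suppose now that $2^\kappa=\kappa^+$. Shelah [23] proved that $\diamondsuit$ then holds on every stationary subset of $\kappa^+$ consisting of points of cofinality different from $\operatorname{cf}\kappa$. So $\diamondsuit(Z)$ holds, and Jensen's construction [11] applies as follows.

Build a normal splitting tree on the ordinals below $\kappa^+$, level by level. Given a limit $\alpha$, a club $C\in\mathcal C_\alpha$ and a node $x$ below level $\alpha$, define a canonical chain. At each level in $C$ above $x$, take the least node lying above $x$ and above all earlier choices. Put a node on level $\alpha$ above each branch obtained in this way, with one exception. If $\alpha\in Z$ and the diamond sequence guesses a maximal antichain of the tree so far, use only those $x$ that extend a member of that antichain.

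The canonical chains can always be continued at $\beta\in\operatorname{acc}(C)$, because $C\cap\beta\in\mathcal C_\beta$ and $\beta\notin Z$. Each level has size at most $\kappa\cdot\nu=\kappa$. Every maximal antichain is guessed and sealed at some level in $Z$, so it has size at most $\kappa$. The tree is therefore Souslin. ∎

## 7. A remaining question

Theorems A and B include the case $\lambda=\omega$, but the proof of Theorem C needs $\lambda>\omega$. I do not know whether GCH together with $\square_{\aleph_n}$ for all $n<\omega$ is consistent with the tree property at $\aleph_{\omega+1}$.

## References

1. W. W. Comfort and S. Negrepontis, *The Theory of Ultrafilters*, Springer, 1974.
2. J. Cummings, Notes on singular cardinal combinatorics, *Notre Dame J. Formal Logic* 46 (2005).
3. J. Cummings, Iterated forcing and elementary embeddings, in *Handbook of Set Theory*, Springer, 2010.
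4. J. Cummings, M. Foreman and M. Magidor, Squares, scales and stationary reflection, *J. Math. Logic* 1 (2001).
5. J. Cummings, M. Foreman and M. Magidor, The non-compactness of square, *J. Symbolic Logic* 68 (2003).
6. J. Cummings, M. Foreman and M. Magidor, Canonical structure in the universe of set theory I, *Ann. Pure Appl. Logic* 129 (2004).
7. M. Eskew and Y. Hayut, On the consistency of local and global versions of Chang's Conjecture, *Trans. Amer. Math. Soc.* 370 (2018).
8. M. Golshani, Analogues of Silver's theorem for tree property, MathOverflow question 267270 (2017).
9. Y. Hayut, Magidor–Malitz reflection, *Arch. Math. Logic* 56 (2017).
10. T. Jech, *Set Theory*, third millennium edition, Springer, 2003.
11. R. Jensen, The fine structure of the constructible hierarchy, *Ann. Math. Logic* 4 (1972).
12. J. Krueger, Namba forcing and no good scale, *J. Symbolic Logic* 78 (2013).
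13. C. Lambie-Hanson and P. Lücke, Squares, ascent paths, and chain conditions, arXiv:1709.04537.
14. C. Lambie-Hanson and A. Rinot, Knaster and friends III: Subadditive colorings, arXiv:2106.10730.
15. R. Laver, Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing, *Israel J. Math.* 29 (1978).
16. M. Levine, On compactness of weak square at singulars of uncountable cofinality, *J. Symbolic Logic*, published online 2024; arXiv:2208.09380.
17. M. Levine and H. Mildenberger, Good scales and non-compactness of squares, arXiv:2412.16071.
18. M. Magidor and S. Shelah, The tree property at successors of singular cardinals, *Arch. Math. Logic* 35 (1996).
19. I. Neeman, The tree property up to $\aleph_{\omega+1}$, *J. Symbolic Logic* 79 (2014).
20. A. Rinot, Z. You and J. Yuan, Ketonen's question and other cardinal sins, arXiv:2408.01547.
21. A. Shani, Fresh subsets of ultrapowers, *Arch. Math. Logic* 55 (2016).
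22. S. Shelah, On successors of singular cardinals, in *Logic Colloquium '78*, North-Holland, 1979.
23. S. Shelah, Diamonds, *Proc. Amer. Math. Soc.* 138 (2010).
24. S. Todorcevic, Partitioning pairs of countable ordinals, *Acta Math.* 159 (1987).
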